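\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Foliations and growth]{Foliations of Lawson's cones and entire anisotropic minimal graphs of superexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all power rates at which the leaves of an invariant foliation by anisotropic minimizers can approach the cone over $\mathbb{S}^k\times\mathbb{S}^l$. We then build entire solutions to equations of minimal surface type from these foliations. This proves a conjecture of Mooney and Yang for all $k,\,l\geq 1$. It also gives solutions with arbitrarily fast polynomial growth in $\R^5$, and solutions that grow faster than exponentially in $\R^6$.
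\end{abstract}
\maketitle

\section{Introduction}
Bombieri, De Giorgi and Giusti \cite{BDG} proved that the Simons cone minimizes area by foliating its two sides, and they constructed an entire minimal graph asymptotic to the cylinder over it. Simon \cite{Si1} found further entire minimal graphs, and related their growth to the rate at which the leaves approach the cone. It is an old question whether every entire minimal graph has polynomial growth (see \cite{BG}, \cite{M2}).

We study these matters for the functionals
$$A_\Phi(\Sigma)=\int_\Sigma\Phi(\nu)\,dA.$$
Here $\Phi$ is an \emph{integrand}: a one-homogeneous function that is smooth and positive away from $0$, with uniformly convex sub-level sets. The equation solved by a critical graph is said to be of minimal surface type. Its entire solutions in $\R^n$ are linear when $n\leq3$ (\cite{J}, \cite{Si2}).

Fix $k,\,l\geq1$, write $z=(x,y)\in\R^{k+1}\times\R^{l+1}=\R^n$, and let
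$$C_{kl}=\{|x|=|y|\},\qquad d=k+l=n-2,\qquad m=\frac{d-1}{2}.$$
Morgan \cite{Mor} showed by calibration that $C_{11}$ minimizes some $A_\Phi$. Mooney and Yang \cite{MY1} showed for all $k,\,l$ that there are analytic integrands for which both sides of $C_{kl}$ are foliated by minimizers. Their leaves approach the cone like $|z|^{-\mu}$, with $\mu<m$ bounded independently of $k$ and $l$, and they doubted that $\mu$ can be taken close to $m$ in general. They also conjectured that each of their integrands gives rise to an entire solution whose gradient grows like $|z|^\mu$ \cite[Conjecture 3.1]{MY1}.

In \cite{MY2} they constructed solutions in $\R^4$ that grow like $|z|^{1+\mu}$, for any $\mu\in(0,1/2)$. That argument extends to $k=l$, but it relies on odd symmetry and leaves the case $k\neq l$ open. Earlier, Mooney \cite{M1} had found a quadratic solution in $\R^6$. Yang \cite{Y} recently proved that the gradient of a nonlinear entire solution grows at least like a positive power, depending on the integrand. We address the opposite direction.

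\begin{quest}\label{Q}
How fast can an entire solution to an equation of minimal surface type grow?
\end{quest}

We call an object \emph{invariant} if it is invariant under $O(k+1)\times O(l+1)$. An invariant integrand has \emph{type} $(\gamma_+,\gamma_-)$ if $C_{kl}$ is critical, and there are critical hypersurfaces
$$\Sigma_+=\{|y|=\sigma_+(|x|)\},\qquad \Sigma_-=\{|x|=\sigma_-(|y|)\}$$
such that $\sigma_\pm$ are smooth and even, $\sigma_\pm(0)=1$, $\sigma_\pm(\tau)>|\tau|$, and
$$\sigma_\pm(\tau)=\tau+(c_\pm+o(1))\,\tau^{-\gamma_\pm}\quad\text{as }\tau\to\infty,\qquad c_\pm>0.$$
In that case the dilations of $\Sigma_\pm$ foliate the two sides of $C_{kl}$, and both they and $C_{kl}$ minimize $A_\Phi$. Our first result is the sharp form of the main theorem of \cite{MY1}.

\begin{thm}\label{Fol}
Let $k,\,l\geq1$ and $\gamma_\pm>0$. There is an analytic invariant integrand of type $(\gamma_+,\gamma_-)$ if and only if $\gamma_\pm<k+l-1$, and either $\gamma_+=\gamma_-$ or $\gamma_++\gamma_-=k+l-1$.
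\end{thm}

The integrands with different rates on the two sides lead to very fast growth.

\begin{thm}\label{Graph}
Let $0<s<m$, $\mu=m-s$ and $\gamma=m+s$. Let $\Phi$ be any invariant integrand of type $(\mu,\mu)$, or of type $(\gamma,\mu)$ with $s\leq1$. Then there are an integrand $\Psi$ on $\R^{n+1}$ extending $\Phi$ and a smooth function $u:\R^n\to\R$ whose graph minimizes $A_\Psi$ and blows down to $C_{kl}\times\R$. As $R\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] If the type is $(\mu,\mu)$, then
$$\sup_{B_R}|u|\asymp R^{1+\mu},\qquad\sup_{B_R}|\nabla u|\asymp R^\mu.$$
\item[(b)] If the type is $(\gamma,\mu)$ and $s<1$, then
$$\sup_{B_R}u=R^{1+\frac m{1+s}+o(1)},\qquad\sup_{B_R}(-u)=R^{1+\frac m{1-s}+o(1)}.$$
\item[(c)] If the type is $(\gamma,\mu)$ and $s=1$ (which is possible exactly when $n\geq6$), then
$$\sup_{B_R}u=R^{1+\frac m2+o(1)},\qquad\sup_{B_R}(-u)=\exp\Big(R^{\frac{(n-3)^2}{n+1}+o(1)}\Big).$$
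\end{enumerate}
\end{thm}

Here $\asymp$ means that the ratio stays between positive constants. Part (a) contains \cite[Conjecture 3.1]{MY1}. In $\R^6$, part (c) gives the growth $\exp(R^{9/7+o(1)})$, so the anisotropic version of the polynomial growth question has a negative answer. Say that $u$ has \emph{order} $\alpha$ if $\log\sup_{B_R}|u|/\log R\to\alpha$.

\begin{cor}\label{Orders}
Equations of minimal surface type have entire solutions of every order in $(1,2)\setminus\{3/2\}$ when $n=4$, in $(1,\infty)\setminus\{2\}$ when $n=5$, and in $(1,\infty]$ when $n\geq6$.
\end{cor}

\begin{rem}
The two possible decay rates of a leaf are familiar from the work of Hardt and Simon \cite{HS}, where the slower one characterizes strictly minimizing cones. The idea of prescribing the solution and solving for the integrand is taken from \cite{M1}. The study of Jacobi fields on the tangent cylinder, and of non-concentration along its axis, follows Simon (\cite{Si1}, \cite{Si3}); see also \cite{Sz}. The Jacobi field that appears in (b) is the basic homogeneous solution of the thin obstacle problem \cite{CSS}.
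\end{rem}

The paper is organized as follows. Section \ref{S2} contains the proof of Theorem \ref{Fol}, which is a phase plane argument. In Section \ref{S3} we prove Theorem \ref{Graph}. We obtain the graph as a limit of solutions to a conormal problem, chosen so that the neck radius of the level sets is a concave function of the height. We then find the growth by matching the necks with Jacobi fields on $C_{kl}\times\R$. Section \ref{S4} lists the cases that remain open.

\section{Proof of Theorem \ref{Fol}}\label{S2}

\subsection{Integrand Notation}
Write an invariant integrand as $\Phi=|y|\,\phi(|x|/|y|)$. Ellipticity on $\{y\neq0\}$ means that $\phi''>0$ and $\phi-p\phi'>0$. Set
$$P(p)=\frac{\phi'}{\phi-p\phi'},\qquad\text{so that}\qquad P'=\frac{\phi\phi''}{(\phi-p\phi')^2},\quad\frac{\phi'}\phi=\frac P{1+pP}.$$
Up to a constant factor, choosing $\Phi$ on $\{|x|\leq|y|\}$ thus amounts to choosing a smooth odd function $P$ on $[-1,1]$ with $P'>0$. To treat the other side we exchange $k$ and $l$ and replace $P(p)$ by $1/P(1/p)$.

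\subsection{Euler-Lagrange ODE}
The hypersurface $\{|y|=\sigma(|x|)\}$ is critical when $\sigma$ is critical for $\int\tau^k\sigma^l\phi(\sigma')\,d\tau$. With $q=\tau/\sigma$, $p=\sigma'$, and a dot denoting $\tau\,d/d\tau$, this reads
\begin{equation}\label{ODE}
\dot q=q(1-qp),\qquad P'(p)\,\dot p=(1+pP)(lq-kP).
\end{equation}
The origin is a saddle with eigenvalues $1$ and $-k$. Its unstable manifold gives the smooth even solution with $\sigma(0)=1$, which we call the regular solution.

The cone is critical if and only if $P(1)=l/k$, which we assume from now on. Then $(1,1)$ is a sink. Its eigenvalues are $-1-\mu$ and $-1-\gamma$, where
\begin{equation}\label{Roots}
\mu+\gamma=d-1,\qquad\mu\gamma=\frac{dl}{kP'(1)}=\frac{kl\,\phi(1)}{d\,\phi''(1)}>0.
\end{equation}
These numbers are the same for the two sides. The rates $\gamma_\pm$ must belong to $\{\mu,\gamma\}$, which proves the necessity in Theorem \ref{Fol}.

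Now fix $0<\mu\leq m$ and $\gamma=d-1-\mu$, and consider integrands satisfying (\ref{Roots}). A trajectory that tends to the sink satisfies
$$1-q=(c+o(1))\,\tau^{-1-\mu},$$
with an extra factor $\log\tau$ if $\mu=m$. If $c=0$, then $1-q=(c'+o(1))\tau^{-1-\gamma}$ with $c'\neq0$. By variation of constants, $c$ depends continuously on the trajectory and on $P$, and the $o(1)$ is locally uniform in these data.

Along the regular solution we have $0<kP<lq$ as long as $q\leq1$. Indeed, this holds near the saddle, and at a first zero of $lq-kP$ its derivative would be $l\dot q>0$. So $q$ and $p$ increase and $p<1$, and there are three possibilities:
\begin{itemize}
\item \emph{crossing:} $q$ reaches $1$ in finite time, transversally;
\item \emph{slow:} $q<1$ for all time, and $c>0$;
\item \emph{fast:} $q<1$ for all time, $c=0$ and $c'>0$.
\end{itemize}
The first two are open conditions in the $C^\infty$ topology, among integrands satisfying (\ref{Roots}). The leaf has rate $\gamma$ in the fast case, and rate $\mu$ in the slow case provided $\mu<m$.

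\begin{lem}\label{Prescribe}
Let $P_*$ be smooth near $p=1$, with $P_*(1)=l/k$ and $P_*'(1)=dl/(k\mu\gamma)$. There are a slow and a crossing choice of $P$ that agree with $P_*$ near $1$.
\end{lem}

\begin{proof}
Given a smooth odd function $p_0(q)$ with $p_0'>0$, consider
\begin{equation}\label{Ric}
\dot q=q(1-qp_0(q)),\qquad\dot P=(1+p_0(q)P)(lq-kP).
\end{equation}
As above, the unstable manifold of the origin is the graph of a smooth odd function $P_0(q)$, with $0<kP_0<lq$ and $P_0'>0$. For the choice $P=P_0\circ p_0^{-1}$, the regular solution of (\ref{ODE}) is $p=p_0(q)$. Taking $p_0=q/2$ defines $P$ on $[0,1/2]$, with $P(1/2)<l/k$. Any extension with $P'>0$ that equals $P_*$ near $1$ is crossing.

For the slow choice take $p_0(1)=1$ and $p_0'(1)=\mu$. Then $(1,l/k)$ is a sink of (\ref{Ric}), with eigenvalues $-1-\mu>-d$, and the second eigenvector is parallel to the $P$-axis. Hence $P_0$ is $C^1$ up to $q=1$, with $P_0'(1)=dl/(k\gamma)$.

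Next let $p=p_1(q)$, for $q<1$ near $1$, be a trajectory of (\ref{ODE}) for $P_*$ that has $c>0$. It is $C^1$ up to $q=1$, with $p_1'(1)=\mu$. So $P_1=P_*\circ p_1$ has the same value and derivative as $P_0$ at $q=1$. With $Q=lq-kP$, both pairs $(p_i,P_i)$ solve
\begin{equation}\label{Alg}
P_q=\frac{(1+pP)Q}{q(1-qp)},\qquad\text{equivalently}\qquad1-p=\frac{(1+P)Q-q(1-q)P_q}{q^2P_q+PQ}.
\end{equation}
Differentiating the first form gives $(1-q)P_i''\to0$ as $q\to1$.

Use a cutoff to pass from $P_0$ to $P_1$ on $\{\eps\leq1-q\leq2\eps\}$. On this interval the glued function differs from $P_1$ by $o(\eps^{1-i})$ in the $i$-th derivative, $i\leq2$. Define $p(q)$ by the second form of (\ref{Alg}). Its right side is $1-q$ times a smooth function of $q$, $P$, $Q/(1-q)$ and $P_q$, so $dp/dq=\mu+o(1)$ on the gluing interval. For $\eps$ small, $p$ and $P$ therefore both have positive derivative in $q$. Viewed as a function of $p$, $P$ equals $P_*$ near $1$, and its regular solution ends along $p_1$.
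\end{proof}

\subsection{Proof of the Foliation Theorem}
\begin{proof}[{\bf Proof of Theorem \ref{Fol}}]
Fix a smooth invariant germ of $\Phi$ along $\{|x|=|y|\}$ that satisfies $P(1)=l/k$ and (\ref{Roots}). Lemma \ref{Prescribe} extends it to each side in a slow way and in a crossing way. This gives four integrands. Bilinear interpolation between them gives a family of integrands indexed by $[0,1]^2$. The side $\{|y|>|x|\}$ is slow on the left edge of the square and crossing on the right edge. The other side is slow on the bottom edge and crossing on the top edge.

Each of the four integrands is $|z|$ times a smooth function of $(|x|^2-|y|^2)/|z|^2$. Replace these functions by polynomials that are $C^\infty$-close to them and have the same $2$-jet at $0$. The new family is analytic, and by openness it behaves in the same way on the edges.

For each side consider, on the square, the distance to the set of non-slow parameters minus the distance to the set of non-crossing parameters. This function is continuous, has opposite signs on the corresponding pair of edges, and vanishes only at fast parameters. By the Poincar\'e-Miranda theorem the two functions have a common zero, which has type $(\gamma,\gamma)$. When $\mu<m$, the bottom and left edges contain the types $(\gamma,\mu)$ and $(\mu,\gamma)$, and their common corner has type $(\mu,\mu)$.
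\end{proof}

\section{Proof of Theorem \ref{Graph}}\label{S3}

\subsection{Notation and Preliminaries}
Let $w=\pm\lambda^{1+\gamma_\pm}$ on $\lambda\Sigma_\pm$ and $w=0$ on $C_{kl}$. This function is locally Lipschitz. The field $X=\nabla\Phi(\nabla w)$ extends continuously to $\R^n\setminus\{0\}$, is divergence-free, and calibrates the sets $\{w>c\}$. In a ball centered at $0$, any nontrivial set calibrated by $X$ is of this form. In particular, $\{w>c\}$ is the only minimizer with its own boundary values in such a ball.

Multiply $\Phi$ by a constant so that $\phi(1)\phi''(1)=1$. Let $\Phi_*$ be a regularized maximum of $\Phi^2$ and a small multiple of $1+|z|^2$. Let $\Psi$ be the integrand on $\R^{n+1}$ whose unit ball is $\{\Phi_*(z)+t^2\leq1\}$. It is invariant and even in $t$, and $\Psi^2=\Phi^2+t^2$ near $\{t=0\}$. Put $F=\Psi(\cdot,1)$ and $E_*=\{|y|>|x|\}\times\R$.

From now on a \emph{minimizer} is a set whose boundary locally minimizes $A_\Psi$. We use two standard facts.
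\begin{enumerate}
\item[(F1)] Minimizers satisfy uniform density estimates and are compact in $L^1_{loc}$. Their boundaries converge locally in Hausdorff distance, and smoothly near regular points of the limit. The singular set has zero $\mathcal H^{n-2}$ measure (\cite{ASS}, \cite{DPM}).
\item[(F2)] A $BV$ function locally minimizes $\int F(Du)$ if and only if its subgraph is a minimizer, and it is then smooth (\cite{LU}, \cite{GMS}).
\end{enumerate}

We use the coordinates
$$a=|x|,\qquad b=|y|,\qquad r=\frac{a+b}2,\qquad v=b-a,$$
and call $\{z=0\}$ the axis. For a hypersurface $\{b=f(a,t)\}$ with $f_t$ small, the Euler-Lagrange operator $\mathcal M$ is given by
\begin{equation}\label{EL}
\phi''(1)\,\mathcal Mf=G_{11}f_{aa}+2G_{12}f_{at}+G_{22}f_{tt}+\frac{kG_1}a-l\,\frac{G-f_aG_1-f_tG_2}f,
\end{equation}
where $G(p_1,p_2)=(\phi(p_1)^2+p_2^2)^{1/2}$ is evaluated at $(f_a,f_t)$. Near $C_{kl}\times\R$ we instead write solutions as graphs $v=v(r,t)$. If $\|v\|=|v|+r|Dv|+r^2|D^2v|$ is small compared to $r$, then by (\ref{Roots})
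\begin{equation}\label{Lin}
\cL v:=v_{rr}+\frac drv_r+\frac{\mu\gamma}{r^2}v+v_{tt}=O(r^{-3}\|v\|^2).
\end{equation}
We have $\cL(r^{-\mu}h)=r^{-\mu}\Delta_sh$, where $\Delta_s=\partial_r^2+\frac{1+2s}r\partial_r+\partial_t^2$. Every solution $J\geq0$ of $\Delta_sJ=0$ in $\{r>0\}$ has the form
\begin{equation}\label{Rep}
J(r,t)=c+\int_\R\big(r^2+(t-\tau)^2\big)^{-s-1/2}\,d\varpi(\tau),
\end{equation}
with $c\geq0$ and $\varpi$ a nonnegative measure. This is the Martin representation of the positive eigenfunction $r^{s+1/2}J$ of the hyperbolic Laplacian \cite{Su}. As $r\to0$, $r^{2s}J$ tends weakly to a fixed positive multiple of $\varpi$.

\subsection{Construction of the Minimizer}
The next lemma uses a conjugate function, a classical tool for minimal graphs \cite{JS}.

\begin{lem}\label{Approx}
For $\theta<1$ close to $1$ there is a smooth invariant solution $u_\theta$ of $\operatorname{div}\nabla F(\nabla u)=0$ in $B_1$, with $u_\theta(0)=0$, that is convex in $b$ on $\{a=0\}$ and concave in $a$ on $\{b=0\}$. The subgraphs of $u_\theta$ converge locally to $E_*$ as $\theta\to1$.
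\end{lem}

\begin{proof}
Minimize
$$I_\theta(u)=\int_{B_1}F(Du)-\theta\int_{B_1}X\cdot Du$$
over $BV(B_1)$. Since $X\cdot p\leq\Phi(p)\leq F(p)$, the functional is coercive modulo constants. It is lower semicontinuous by Reshetnyak's theorem. As $\operatorname{div}X=0$, a minimizer $u$ locally minimizes $\int F(Du)$, so it is smooth. Normalize $u(0)=0$. By strict convexity $u$ is unique, hence invariant.

We now work in the quarter disc $\Omega$ of the $(a,b)$-plane. An invariant, bounded, divergence-free field $Y$ has a conjugate function $\psi$, which vanishes on the coordinate axes and satisfies
$$\psi_a=a^kb^lY^b,\qquad\psi_b=-a^kb^lY^a.$$
Let $\psi$ and $\psi_0$ correspond to $Y=\nabla F(\nabla u)$ and to $X$. The function $\psi_0$ is homogeneous of degree $d+1$. The first variation of $I_\theta$ gives $\psi=\theta\psi_0$ on $\partial\Omega$.

Conjugate functions obey a comparison principle. Suppose that $\psi_i$ corresponds to $Y_i=\nabla F(p_i)$, that $\psi_1\leq\psi_2$ on $\partial\Omega$, and that $\curl p_1\geq\curl p_2$, where $\curl p=\partial_ap^b-\partial_bp^a$. For $\zeta=(\psi_1-\psi_2-\eps)_+$ we have
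$$\int_{\{\zeta>0\}}a^kb^l\,(p_1-p_2)\cdot(Y_1-Y_2)=-\int\zeta\curl(p_1-p_2)\leq0.$$
The strict convexity of $F$ gives $\zeta=0$, so $\psi_1\leq\psi_2$.

For $\theta$ near $1$ we have $\theta X=\nabla F(\bar p)$, where $\bar p$ is a constant positive multiple of $\nabla w/\Phi(\nabla w)$. In $\{b>a\}$ the latter field is $(-p,1)/\phi(p)$, where the slope $p=p(q)$ of the leaf increases with $q=a/b$. Its curl is
$$-\frac{p'(q)}{b\,\phi^2}\big(\phi'+q(\phi-p\phi')\big)<0.$$
The same holds in $\{b<a\}$, and $\bar p$ is locally Lipschitz across the diagonal. Hence $\psi\leq\theta\psi_0$.

For $\rho<1$, the function $\rho^{-d-1}\psi(\rho\,\cdot)$ corresponds to the solution $u(\rho\,\cdot)/\rho$. It is at most $\theta\psi_0=\psi$ on $\partial\Omega$, hence at most $\psi$ in $\Omega$. Since
$$\psi=\frac{a^{k+1}b^l}{k+1}\big(Y^b(0,b)+o(1)\big)\quad\text{as }a\to0,$$
it follows that $Y^b(0,b)$ is nondecreasing in $b$, and therefore so is $u_b(0,b)$. In the same way $u_a(a,0)$ is nonincreasing.

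Finally, testing with large multiples of $w$ shows that $\min I_\theta\to0$ as $\theta\to1$. So any limit of the subgraphs is calibrated by $(X,0)$. Its boundary contains the origin by (F1), so it is $E_*$.
\end{proof}

Call a set \emph{monotone} if its horizontal slices are nonincreasing in $t$.

\begin{lem}\label{Limit}
There is an invariant monotone minimizer $E$ in $\R^{n+1}$, with boundary $M$, that has the following properties.
\begin{enumerate}
\item[(i)] $E/\rho\to E_*$ as $\rho\to\infty$.
\item[(ii)] Over $\mathcal O=\{r\geq\max(1,|t|)\}$, $M$ is a graph $v(r,t)$ with $v_t\geq0$ and $v\not\equiv0$.
\item[(iii)] There are concave nondecreasing functions $\lambda_\pm\geq0$ on $(0,\infty)$ such that $M$ contains the points $(a,b,t)=(0,\lambda_+(t),t)$ and $(\lambda_-(t),0,-t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e(E,\rho)=\rho^{-n-1}|(E\triangle E_*)\cap B_\rho|$, and fix a small $\eta_0>0$. For the subgraph of $u_\theta$, the quantity $e$ tends to $|B_1|/2$ as $\rho\to0$. For $\theta$ near $1$, let $\rho_\theta$ be the largest $\rho\leq1/2$ at which it equals $\eta_0$. By Lemma \ref{Approx}, $\rho_\theta\to0$. Dilate by $1/\rho_\theta$ and pass to a limit. We get an invariant monotone minimizer $E$ with $e(E,1)=\eta_0$ that is \emph{flat}, meaning that $e(E,\rho)\leq\eta_0$ for all $\rho\geq1$.

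By (F1), a flat invariant minimizer is a graph over $\mathcal O$ with $\|v\|/r$ small, and monotonicity gives $v_t\geq0$. The restrictions of the rescaled $u_\theta$ and $-u_\theta$ to the two coordinate axes have concave inverses, which are locally bounded by flatness. Their limits give (iii).

We claim that a flat invariant monotone minimizer with $v\equiv0$ on $\mathcal O$ is $E_*$. Orbits in $\{ab>0\}$ have dimension $n-2$, so the boundary is smooth there. The strong maximum principle for the vertical component of the normal, together with uniqueness for (\ref{ODE}), shows that the set agrees with $E_*$ near all of $(C_{kl}\setminus\{0\})\times\R$. Let $D$ be $E_*\setminus E$ or $E\setminus E_*$. Filling in or removing $D\cap B_\rho$ shows that the perimeter of $D$ in $B_\rho$ is at most $C\frac d{d\rho}|D\cap B_\rho|$. If $|D|>0$, the isoperimetric inequality then gives $|D\cap B_\rho|\geq c(\Psi)\rho^{n+1}$ for large $\rho$. This contradicts flatness when $\eta_0<c(\Psi)$. The claim follows, and with it (ii).

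Next, if $\eta_0$ is small then
$$v_t(2\rho,0)\leq2^{-\mu/2}v_t(\rho,0)\quad\text{for all }\rho\geq1.$$
Otherwise we could let $\eta_0\to0$, rescale, and normalize $v_t$. By the Harnack inequality the limit would be a positive solution $r^{-\mu}J$ of $\cL(r^{-\mu}J)=0$ in $\{r>0\}$ with $J(2,0)>J(1,0)$, contrary to (\ref{Rep}).

So any blow-down of $E$ has $v_t(1,0)=0$, and hence $v_t\equiv0$ in $\{r>|t|\}$. Its function $v$ is then a complete trajectory of (\ref{ODE}) that stays close to the sink, so $v\equiv0$. The claim now gives (i).
\end{proof}

Let $M_\rho=M/\rho$ have graph function $v_\rho$, and set
$$\eps(\rho)=\big(|v_\rho|+|\partial_rv_\rho|+\partial_tv_\rho\big)(1,0).$$
By Lemma \ref{Limit}, the strong maximum principle and ODE uniqueness, $\eps(\rho)$ is positive and tends to $0$. The Harnack inequality and interior estimates bound $\partial_tv_\rho/\eps(\rho)$ and its derivatives locally in $\{r>0\}$. The equation restricted to $\{t=0\}$ then bounds $v_\rho/\eps(\rho)$. In particular $\eps(2\rho)\asymp\eps(\rho)$.

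Given $\rho_j\to\infty$, we use the index $j$ for quantities at scale $\rho_j$, and we pass to subsequences freely. We then have
\begin{equation}\label{Blowdown}
v_j/\eps_j\to r^{-\mu}h\ \text{ in }C^\infty_{loc}(\{r>0\}),\qquad\Delta_sh=0,\quad h_t\geq0,\quad h\not\equiv0.
\end{equation}
Let $c$ and $\varpi$ represent $h_t$ as in (\ref{Rep}). If $h$ is bounded near an interval of the axis, then $\varpi$ vanishes on it and $h$ is a smooth function of $(r^2,t)$ there. The trace of $h$ on that interval is not identically zero, since otherwise $c=0$, $\varpi=0$ and $h\equiv0$.

\subsection{Behavior Near the Axis}
We treat $t>0$. The case $t<0$ follows by exchanging $x$ and $y$. Let
$$\delta(\rho)=\lambda_+(\rho)/\rho,\qquad W_\rho(r)=\delta(\rho)^{1+\gamma_+}r^{-\gamma_+}+\eps(\rho)\,r^{-\mu}.$$
We have $\delta(\rho)\to0$ by Lemma \ref{Limit}(i), and $\lambda_+(t)\leq\lambda_+(2t)\leq2\lambda_+(t)$ by concavity. Fix $0<\eta<\min(1,2s)$.

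\begin{lem}\label{Expand}
Let $W_j=D_jW_{\rho_j}$, where $D_j\geq1$ and $W_j(1)\to0$, and define $r_j$ by $W_j(r_j)=r_j$. Assume that $|v|\leq CW_j(r)$ on $M_j\cap\{r\leq1,\,t\in I\}$, for an open interval $I\Subset(0,\infty)$.
\begin{enumerate}
\item[(i)] If $t_j\to t\in I$, then the dilations of $M_j$ by $1/r_j$ about $(0,t_j)$ converge to $\Lambda\Sigma_+\times\R$, where $\Lambda=\lim\lambda_+(\rho_jt)/(\rho_jr_j)$. When $\Lambda=0$ this means $C_{kl}\times\R$.
\item[(ii)] There is $K$ such that, for $\zeta\in C_c^\infty(I)$ and $Kr_j\leq r\leq1$,
\begin{equation}\label{Exp}
\int v_j\zeta\,dt=\xi_jr^{-\gamma}+\xi_j'r^{-\mu}+O\big(r^\eta+(r_j/r)^\eta\big)W_j(r).
\end{equation}
The constants $\xi_j,\,\xi_j'$ satisfy $|\xi_j|\leq Cr_j^\gamma W_j(r_j)$ and $|\xi_j'|\leq CW_j(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $r_j\geq\delta_j$, $r_j\to0$, and $W_j(r)/r\leq r_j/r$ for $r\geq r_j$. By (F1) and interior estimates, $M_j$ is a single graph with $\|v_j\|\leq CW_j$ for $Kr_j\leq r\leq1$, locally in $t\in I$.

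A limit as in (i) bounds an invariant monotone minimizer, and it is a graph over the cylinder for $r\geq K$. By concavity it contains $(0,\Lambda,t')$ for every $t'\in\R$. Its limits under vertical translation to $\pm\infty$ are cylinders over invariant minimizers of $A_\Phi$ whose boundaries meet each large sphere in one orbit. These minimizers are therefore of the form $\{w>c\}$, and both boundaries pass through $(0,\Lambda)$. So they coincide, and monotonicity gives (i).

By (\ref{Lin}), $\bar v=\int v_j\zeta\,dt$ satisfies
$$r^2\bar v''+dr\bar v'+\mu\gamma\,\bar v=O(r^2+r_j/r)\,W_j(r).$$
The right side is bounded by multiples of the powers $r^{-\mu\pm\eta}$ and $r^{-\gamma_+\pm\eta}$. None of these solves the homogeneous equation, so variation of constants gives (\ref{Exp}). The bounds on $\xi_j$ and $\xi_j'$ follow by evaluating at two radii near each end of $[Kr_j,1]$.
\end{proof}

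\begin{lem}\label{Tube}
For $I\Subset(0,\infty)$ and $\rho$ large, $|v|\leq C_IW_\rho(r)$ on $M_\rho\cap\{r\leq1,\,t\in I\}$.
\end{lem}

\begin{proof}
Let $D(\rho)$ be the supremum of $|v|/W_\rho(r)$ on $M_\rho\cap\{r\leq1,\,1\leq t\leq2\}$. Then $D(\rho)W_\rho(1)\to0$. Hence $D(\rho)\leq\rho^C$, by the doubling property of $\eps$. Since $\eps$ and $\delta$ are both doubling, it suffices to bound $D(2^i)$.

Suppose that $D(2^i)$ is unbounded. Maximize $D(2^i)\,2^{-(C+1)|i-i'|}$ over $i$, for indices $i'$ at which $D$ is large. This gives $\rho_j\to\infty$ such that
$$D_j:=D(\rho_j)\to\infty,\qquad D(2^{\pm1}\rho_j)\leq C'D_j.$$
Lemma \ref{Expand} then applies with $I=(1/2,4)$, and $\Lambda=0$ because $D_j\to\infty$.

Fix $L$ large. For $1\leq t\leq2$ and $r\leq Lr_j$ we have $|v|=o(W_j)$ by Lemma \ref{Expand}(i). The same holds for $r\geq1/L$ by (\ref{Blowdown}). Both statements hold locally uniformly in $t\in I$. The ratio $(\xi_jr^{-\gamma}+\xi_j'r^{-\mu})/W_j(r)$ is monotone in $r$, so on $[Lr_j,1/L]$ it is controlled by its values at the endpoints. Thus (\ref{Exp}) gives
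$$\Big|\int v_j\zeta\,dt\Big|\leq(CL^{-\eta}+o(1))\,W_j\quad\text{on }[Lr_j,1/L].$$
Apply this to two functions $\zeta\geq0$ of unit mass, supported on either side of $[1,2]$. As $v_j$ is monotone in $t$, we conclude that $|v|\leq W_j/2$ on $M_j\cap\{r\leq1,\,1\leq t\leq2\}$ for $L$ and $j$ large. This contradicts the definition of $D_j$.
\end{proof}

From now on $D_j=1$. Set
$$A_j=c_+\delta_j^{1+\gamma_+},\qquad S(t)=\lim_j\big(\lambda_+(\rho_jt)/\lambda_+(\rho_j)\big)^{1+\gamma_+},$$
with $S=1$ if $\lambda_+\equiv0$. By concavity, $S$ is positive, nondecreasing and continuous on $(0,\infty)$, and the convergence is locally uniform.

\begin{lem}\label{Match}
If $\gamma_+=\mu$, then $A_j/\eps_j\to\alpha\in[0,\infty)$, $h$ is locally bounded near the half-axis $\{r=0,\,t>0\}$, and $h(0,t)=\alpha S(t)$.

If $\gamma_+=\gamma$, then $r_j\asymp\delta_j$ and one of the following holds.
\begin{enumerate}
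\item[(I)] $A_j/\eps_j\to\alpha\in(0,\infty)$, and $r^{2s}h\to\alpha S$ as $r\to0$. In this case set $h_0=0$.
\item[(II)] $A_j/\eps_j\to0$, and $h$ is locally bounded near the half-axis, with trace $h_0\not\equiv0$.
\end{enumerate}
In both cases, for $\delta_j\ll r\ll1$ and locally uniformly in $t>0$,
\begin{equation}\label{Two}
v_j=A_j(S(t)+o(1))\,r^{-\gamma}+\eps_j(h_0(t)+o(1))\,r^{-\mu}.
\end{equation}
\end{lem}

\begin{proof}
We evaluate (\ref{Exp}) at $r=Lr_j$ and at $r=1/L$, and let first $j$ and then $L$ tend to infinity. In this limit Lemma \ref{Expand}(i) gives $v_j=A_jSr^{-\gamma_+}+o(W_j)$ at the inner radius, and (\ref{Blowdown}) applies at the outer radius.

If $\gamma_+=\mu$, the term $\xi_jr^{-\gamma}$ is negligible at both radii. The inner one gives $\xi_j'=A_j\int S\zeta+o(A_j+\eps_j)$. Comparing with the outer one shows that $A_j=O(\eps_j)$ and that $\int h(r,t)\zeta\,dt\to\alpha\int S\zeta$ as $r\to0$. Lemma \ref{Tube} gives the bound on $h$.

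Now let $\gamma_+=\gamma$. If $\eps_j=O(A_j)$, then $r_j\asymp\delta_j$ and the term $\xi_j'r^{-\mu}$ is negligible. We get $\xi_j=A_j(\int S\zeta+o(1))$, and (I) follows as before.

If instead $A_j=o(\eps_j)$, then $h$ is locally bounded by Lemma \ref{Tube}, so $h_0\not\equiv0$. Also $\xi_j=o(\eps_j)$, so the outer radius gives $\xi_j'=\eps_j(\int h_0\zeta+o(1))$. Suppose that $\delta_j^{1+\mu}=O(\eps_j)$. Then $W_j\asymp\eps_jr^{-\mu}$ for $r\geq r_j$, and since the leaves decay like $r^{-\gamma}$, the inner radius gives $\xi_j'=o(\eps_j)$. This contradicts $h_0\not\equiv0$. Hence $\eps_j=o(\delta_j^{1+\mu})$. It follows that $r_j\asymp\delta_j$, and the inner radius gives $\xi_j=A_j(\int S\zeta+o(1))$.

This proves (\ref{Two}) and the limit in (I) after averaging against $\zeta$. The pointwise statements follow from monotonicity in $t$ and the continuity of $S$ and $h_0$.
\end{proof}

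We always have $\gamma_-=\mu$. So $h$ is locally bounded near the negative half-axis, where its trace is nonpositive and nondecreasing. By (\ref{Rep}),
\begin{equation}\label{Neg}
\operatorname{spt}\varpi\subset[0,\infty),\qquad\int_{[0,1]}\tau^{-2s}\,d\varpi(\tau)<\infty.
\end{equation}
In particular $\varpi$ has no atom at $0$.

\subsection{The Equation for the Neck}
\begin{lem}\label{Neck}
Assume that $\gamma_+=\gamma$.
\begin{enumerate}
\item[(i)] If $s<1$, then {\rm(I)} holds, and $r^{2s}h$ is a smooth function of $(r^2,t)$ near the positive half-axis.
\item[(ii)] If $s=1$, then $\kappa=\lim\eps_j/(A_j|\log\delta_j|)$ is finite, and $S''=-2\kappa h_0$ on $(0,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: barriers.} Let a smooth function $\varphi$ touch $S$ strictly from above at some point. By rescaling we may assume that this point is $1$, so $\varphi(1)=1$. Fix $\beta<-\varphi''(1)$. Write $\sigma=\sigma_+$, and drop the index from $\delta$, $A$ and $g$. For small $|c|$ consider
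$$f_c(a,t)=\lambda\,\sigma(a/\lambda)+g(a),\qquad\lambda=\delta\,(\varphi(t)+c)^{\frac1{1+\gamma}},\qquad g(a)=A\delta^{2-\gamma}\omega(a/\delta).$$
Here $\omega$ is the even solution of
$$\cL_\sigma\omega=\hat\beta(\tau)(1+\tau^2)^{-\gamma/2},\qquad\omega(0)=0,$$
where $\cL_\sigma$ is the linearization of $\mathcal M$ at $\sigma$, and $\hat\beta$ is a smooth even function that equals $\beta$ for large $\tau$.

The coefficients of $\cL_\sigma$ agree with those of $\cL$ up to relative errors $O(\tau^{-1-\gamma})$. Variation of constants therefore gives, for $a\geq2\delta$,
\begin{equation}\label{g}
g=O(Aa^{2-\gamma})\ \text{ if }s<1,\qquad g=Aa^{-\mu}\Big(\frac\beta2\log\frac a\delta+O(1)\Big)\ \text{ if }s=1.
\end{equation}
With $\varrho=(a^2+\delta^2)^{1/2}$, in both cases
$$|g|+\varrho|g'|+\varrho^2|g''|\leq CA\varrho^{2-\gamma}\log(2\varrho/\delta).$$

We insert $f_c$ into (\ref{EL}), for $a\leq1$. The slices of $f_c-g$ are exact leaves. The $t$-derivatives of $f_c$ are $O(A\varrho^{-\gamma})$, and $\partial_t^2f_c=Aa^{-\gamma}(\varphi''+o(1))$ as $a/\delta\to\infty$. The remaining terms that involve $t$-derivatives are quadratic, of size $O(A^2\varrho^{-1-2\gamma})$. Together these contribute $A\varrho^{-\gamma}(\varphi''+\mathcal E)$, where $|\mathcal E|$ is at most a bounded function of $a/\delta$ that vanishes at infinity and does not depend on $\hat\beta$.

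The term linear in $g$ is $A\varrho^{-\gamma}(\hat\beta+O(|\lambda/\delta-1|))$. Here the logarithm is absorbed by the decay of the $\lambda$-dependent part of the coefficients. All other terms containing $g$ are $o(A\varrho^{-\gamma})$, because $A\varrho^{1-\gamma}\log^2(2\varrho/\delta)\to0$ uniformly. Thus
$$\mathcal Mf_c=A\varrho^{-\gamma}\big(\varphi''(t)+\mathcal E+\hat\beta(a/\delta)+O(|\lambda/\delta-1|)+o(1)\big).$$
Choose $\hat\beta\leq\beta$ to be very negative on a large bounded interval. Then $\mathcal Mf_c<0$ for $|t-1|$ and $|c|$ small and $j$ large.

\emph{Step 2: sliding.} We claim that, for small $r_0$ and $\tau_0$, the following is impossible:
\begin{equation}\label{Touch}
\limsup_j\big[r^\gamma(v_j-g)/A-\varphi(t)\big]\leq0
\end{equation}
along all sequences of points with $\delta\ll r\leq r_0$ and $|t-1|\leq\tau_0$, with strict inequality when $r=r_0$ or $|t-1|=\tau_0$.

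Assume that it holds. For $r\gg\delta$, the graph of $f_c$ has $v=A(\varphi+c+o(1))r^{-\gamma}+g(r)$. For $r=O(\delta)$ we have $g=o(\delta)$, and Lemma \ref{Expand}(i) describes $M_j$. So for a small $c_0>0$ and $j$ large, three things hold in $\{r\leq r_0,\,|t-1|\leq\tau_0\}$:
\begin{itemize}
\item $M_j$ lies in $\{b<f_{c_0}\}$;
\item on the boundary of this region, $M_j$ lies in $\{b<f_{-c_0}\}$;
\item at $a=0$, $t=1$, $M_j$ lies above $f_{-c_0}$.
\end{itemize}
Since $f_c$ increases with $c$, some $f_c$ touches $M_j$ from above at an interior point, where $M_j$ is smooth. This contradicts $\mathcal Mf_c<0$. The same argument works from below, with all inequalities reversed.

\emph{Step 3: the case $s<1$.} Suppose that (II) holds. Points at which $S$ can be touched from above, or from below, are dense. So we may assume, by symmetry, that $\varphi$ touches $S$ from above at $1$ and that $h_0(1)<0$. By (\ref{Two}), (\ref{Blowdown}) and (\ref{g}), the bracket in (\ref{Touch}) is at most
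$$S-\varphi+o(1)-c_1(\eps_j/A_j)\,r^{2s}+Cr^2$$
for some $c_1>0$. This contradicts Step 2, so (I) holds.

The function $U=r^{2s}h/\alpha$ is continuous up to the half-axis and solves $\operatorname{div}(r^{1-2s}\nabla U)=0$. Take a small disc centered on the half-axis. Let $U_0$ be the even weak solution of $\operatorname{div}(|r|^{1-2s}\nabla U_0)=0$ with the boundary values of $U$. It is a smooth function of $(r^2,t)$ in the interior \cite{STV}.

If $U>U_0$ somewhere, then for small $c_1>0$ the solution $U-U_0+c_1r^{2s}$ has its maximum at an interior point of the axis. Near that point $U\leq\varphi(t)-c_1r^{2s}/2$, for some smooth $\varphi$ touching $S$ strictly from above. As $2s<2$, (\ref{g}) again gives (\ref{Touch}), a contradiction. Similarly $U\geq U_0$, which proves (i).

\emph{Step 4: the case $s=1$.} Allow $\kappa=\infty$ for now. Suppose that $\varphi$ touches $S$ strictly from above at $1$ and that $\varphi''(1)<-2\kappa h_0(1)$. Choose $2\kappa h_0(1)<\beta<-\varphi''(1)$, and put $\ell=|\log\delta|$. For $r\ll1$ the bracket in (\ref{Touch}) is
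$$S-\varphi+o(1)+r^2\Big(\frac{\eps_j}{A_j}(h_0+o(1))-\frac\beta2\log\frac r\delta+O(1)\Big).$$
If $r\leq1/\ell$, the last term is at most $o(1)$. If $r\geq1/\ell$, then $\log(r/\delta)=(1+o(1))\ell$, and the last term is at most $-c_1r^2\ell$. If $r\leq r_0$ stays away from $0$, the bracket tends to $-\infty$ by (\ref{Blowdown}). This contradicts Step 2, and the same holds from below.

If $\kappa=\infty$, we conclude that $S$ cannot be touched from above where $h_0<0$, nor from below where $h_0>0$. This is absurd, since (II) holds in that case. So $\kappa<\infty$, and $S''=-2\kappa h_0$ in the viscosity sense, hence classically.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[{\bf Proof of Theorem \ref{Graph}}]
We determine $h$ and the growth of $\lambda_\pm$ in each case, and then return to $u$. Let $H=r^\mu v$ on $M$, and write $(r,t)=\rho(\sin\vartheta,\cos\vartheta)$.

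\emph{Step 1: blow-downs in case {\rm(a)}.} Lemma \ref{Match} and (\ref{Neg}) give $\varpi=0$, so $h$ is an affine function of $t$. Its trace has the sign of $t$, so $h=t$ by our normalization. As this holds for every blow-down, $\eps(\rho)=\rho^{-\mu+o(1)}$ and $\lambda_\pm(\rho)^{1+\mu}\asymp\rho^{1+\mu}\eps(\rho)$.

\emph{Step 2: case {\rm(b)}.} The function $(\rho-t)^{-s}$ is annihilated by $\Delta_s$. Consider
$$Z=(\rho-t)^sh_t=(\rho+t)^{-s}r^{2s}h_t\geq0.$$
By Lemmas \ref{Match} and \ref{Neck}, $Z$ is a smooth function of $\rho>0$ and $\xi=\cos\vartheta\in[-1,1]$. It solves $\operatorname{div}(r^{1+2s}(\rho-t)^{-2s}\nabla Z)=0$. Expand $Z$ in the Jacobi polynomials for the weight $(1-\xi)^{-s}(1+\xi)^s$. The $i$-th coefficient $Z_i(\rho)$ solves $(\rho^2Z_i')'=i(i+1)Z_i$, so it is a combination of $\rho^i$ and $\rho^{-i-1}$. Since $Z\geq0$ we have $|Z_i|\leq C_iZ_0$, which forces $Z_i=0$ for $i\geq1$.

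Thus $Z=c_1+c_2/\rho$. Here $c_2=0$, because $h(0,t)$ is bounded as $t\uparrow0$. Integrating in $t$,
$$h=\frac{c_1}{1-s^2}\,\frac{t-s\rho}{(\rho-t)^s}+c_3+c_4r^{-2s}.$$
Boundedness near the negative half-axis gives $c_4=0$, and Lemma \ref{Neck}(i) gives $c_3=0$. Hence $S(t)=t^{1+s}$, and $h(0,-t)$ is a negative multiple of $t^{1-s}$. As this holds for every blow-down, Lemma \ref{Match} gives
\begin{equation}\label{b}
\lambda_+(t)=t^{\frac{1+s}{1+\gamma}+o(1)},\qquad\lambda_-(t)=t^{\frac{1-s}{1+\mu}+o(1)}.
\end{equation}

\emph{Step 3: blow-downs in case {\rm(c)}.} If (I) held, then $S$ would be affine by Lemma \ref{Neck}, so $S(t)\geq t$ on $(0,1]$. But $\varpi([0,t])$ is a positive multiple of $S(t)$, and this contradicts (\ref{Neg}). So (II) holds, $\varpi=0$, and $h=ct-c'$ with $c,\,c'\geq0$ not both zero. Define
$$N_+(\rho)=c_+\lambda_+(\rho)^{1+\gamma},\quad N_-(\rho)=-H(\rho,-\rho),\quad\mathcal K(\rho)=\frac{\rho^2N_-(\rho)}{N_+(\rho)\log(\rho/\lambda_+(\rho))}.$$
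Along a blow-down sequence, for each $\theta>0$,
$$\mathcal K(\rho_j)\to\kappa(c+c'),\qquad\frac{\mathcal K(\theta\rho_j)}{\mathcal K(\rho_j)}\to\frac{\theta^2(c\theta+c')}{(c+c')S(\theta)}.$$
If $\kappa=0$ then $S$ is affine, so $S(2)\leq2$ and the last limit is at least $2$ at $\theta=2$. Thus, for large $\rho$, we have $\mathcal K(2\rho)\geq\frac32\mathcal K(\rho)$ whenever $\mathcal K(\rho)$ is small enough, and $\mathcal K(2\rho)\asymp\mathcal K(\rho)$ always. It follows that $\liminf\mathcal K>0$, so $\kappa>0$ for every blow-down.

Now $S''=2\kappa(c'-ct)$ and $S>0$ on $(0,\infty)$, so $c=0$ and $S=\kappa c't^2+c_1t+c_2$. We have $\mathcal K(\theta\rho_j)\to\kappa c'\theta^2/S(\theta)$, and this is bounded below as $\theta\to0$. Hence $c_1=c_2=0$, $S=t^2$ and $\kappa c'=1$. In summary, as $\rho\to\infty$,
\begin{equation}\label{c}
\mathcal K(\rho)\to1,\quad\frac{N_+(\theta\rho)}{N_+(\rho)}\to\theta^2,\quad N_-(\rho)=\rho^{o(1)},\quad\lambda_-(\rho)^{1+\mu}\asymp N_-(\rho).
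\end{equation}

\emph{Step 4: flux identities.} In cases (a) and (c), $W_\rho(1)$ decays like a power of $\rho$ on both sides. After decreasing $\eta$, the radius $r_j$ is therefore at most $\rho_j^{-2\eta}$. Let
$$\chi=\chi_0\big(r/(R_0^2+t^2)^{(1-\eta)/2}\big),$$
where $\chi_0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and $R_0$ is large. Then $M$ is a graph over the support of $\chi$. There, Lemma \ref{Tube} and (\ref{Blowdown}) bound $\|v\|$, and $\|v\|/r\leq C\rho^{-\eta}$. Let $\mathcal D_\rho$ be the half-disc of radius $\rho$, and let $d\mathfrak m=r^{1+2s}dr\,dt$.

In case (a) we have $r^\mu\|v\|\leq\rho^{1+o(1)}$. By (\ref{Lin}), and since $\nabla\chi$ is supported where $r\asymp\rho^{1-\eta}$,
$$\int_{\mathcal D_\rho}|\Delta_s(\chi H)|\,d\mathfrak m\leq C\rho^{2+2s-\eta'}$$
for some $\eta'>0$. Let $T(\rho)=\rho^{-1}\int_0^\pi\chi H\cos\vartheta\sin^{1+2s}\vartheta\,d\vartheta$. Green's identity gives
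$$\rho^{4+2s}T'(\rho)=\int_{\mathcal D_\rho}t\,\Delta_s(\chi H)\,d\mathfrak m,$$
so $|T'|\leq C\rho^{-1-\eta'}$. By Step 1, $T\asymp\rho^\mu\eps(\rho)=\rho^{o(1)}$. Hence $T$ converges, and its limit is not zero. We conclude that
\begin{equation}\label{a}
\eps(\rho)\asymp\rho^{-\mu},\qquad\lambda_\pm(t)\asymp t^{\frac1{1+\mu}}.
\end{equation}

In case (c) we have $r^\mu\|v\|\leq C(N_+r^{-2}+N_-)$, and the first term is absent for $t<0$. By (\ref{c}), $N_+=\rho^{2+o(1)}$. So the term $\chi\Delta_1H$, and the cutoff terms in $\{t<0\}$, contribute $o(\rho N_+(\rho))$ to $\int_{\mathcal D_\rho}\Delta_1(\chi H)\,d\mathfrak m$. On the support of $\nabla\chi$ in $\{t>0\}$, (\ref{Two}) and interior estimates give
$$H=(1+o(1))N_+(t)\,r^{-2},\qquad\nabla H=N_+(t)\,r^{-3}\big((-2,0)+o(1)\big).$$
The cutoff terms at height $t$ thus integrate in $r$ to
$$(1+o(1))N_+(t)\int(r\chi_{rr}-\chi_r)\,dr=-(2+o(1))N_+(t).$$
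Let $T(\rho)=\int_0^\pi\chi H\sin^3\vartheta\,d\vartheta$. By Step 3, $T=-(\frac43+o(1))N_-$. The divergence theorem and (\ref{c}) give
$$\rho^4T'=\int_{\mathcal D_\rho}\Delta_1(\chi H)\,d\mathfrak m=-\Big(\frac23+o(1)\Big)\rho N_+(\rho).$$
Since $\mathcal K\to1$ and $\lambda_+=\rho^{2/(m+2)+o(1)}$,
$$\frac{\rho T'}T=\frac{1+o(1)}{2\log(\rho/\lambda_+)}=\frac{m+2}{2m}\cdot\frac{1+o(1)}{\log\rho}.$$
Integrating, and using $1+\mu=m$, we obtain
\begin{equation}\label{cc}
\lambda_+(t)=t^{\frac2{m+2}+o(1)},\qquad\lambda_-(t)=(\log t)^{\frac{m+2}{2m^2}+o(1)}.
\end{equation}
Note that $2m^2/(m+2)=(n-3)^2/(n+1)$.

\emph{Step 5: the entire solution.} In all three cases we have shown that $r_j\asymp\delta_j$ on both sides, and that $\lambda_\pm\to\infty$. By Lemma \ref{Expand}(i), for large $t$ the slice of $E$ at height $t$ misses $B_{\lambda_+(t)/2}$, and the slice at height $-t$ contains $B_{\lambda_-(t)/2}$. So $E$ is the subgraph of a locally bounded function $u$ on $\R^n$, which is smooth by (F2). Together with Lemma \ref{Limit}(iii), this gives
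$$\lambda_\pm^{-1}(R)\leq\sup_{B_R}(\pm u)\leq\lambda_\pm^{-1}(2R)$$
for large $R$. The stated growth of $u$ follows from (\ref{a}), (\ref{b}) and (\ref{cc}).

\emph{Step 6: the gradient in case {\rm(a)}.} Where $M$ is a graph over the cylinder, $|\nabla u|\asymp1/v_t$. For $|t|\leq2r$, Step 1 and (\ref{a}) give $v_t\asymp r^{-\mu}$. This proves the lower bound on $\sup_{B_R}|\nabla u|$, and the upper bound at these points.

For the remaining points we may assume that $t>0$, and rescale so that $t=1$. Let $J=r^\mu\partial_tv_j/\eps_j$, which tends to $1$ locally uniformly in $\{r>0\}$. Differentiating the equation in $t$, and using the Harnack inequality and interior estimates, we get
$$|\Delta_sJ|\leq C\,(r_j/r)\,r^{-2}J\quad\text{for }r\geq Kr_j.$$
On $\{Kr_j\leq r\leq\frac12,\ |t-1|\leq\frac12\}$ consider
$$\underline J=\frac14\Big(1-8(t-1)^2+\frac{4r^2}{1+s}-2\Big(\frac{Kr_j}r\Big)^\eta\Big).$$
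We have $\underline J\leq\frac12$ everywhere, $\underline J\leq J$ on the boundary, and
$$\Delta_s\underline J=\tfrac12\eta(2s-\eta)(Kr_j/r)^\eta r^{-2}.$$
For $K$ large, $J-\underline J$ therefore has no negative interior minimum. Hence $J(r,1)\geq1/8$ for $4^{1/\eta}Kr_j\leq r\leq1/2$.

For smaller $r$, $M_j/r_j$ converges smoothly to the cylinder over a leaf. The Harnack inequality for the vertical component of the normal shows that $|\nabla u|$ there is comparable to its value at $r=4^{1/\eta}Kr_j$. Scaling back and using (\ref{a}), we get $|\nabla u|\leq C|z|^\mu$ for large $|z|$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{Orders}}]
Combine Theorems \ref{Fol} and \ref{Graph}. Part (a) gives the orders in $(1,1+m)$. Part (b) gives $1+m/(1-s)$ for $0<s<\min(1,m)$, which fills $(3/2,2)$ when $n=4$ and $(2,\infty)$ when $n=5$. For $n\geq6$, part (a) gives order $2$ and part (c) gives infinite order. The other orders come from $n=5$, by extending the integrand and letting $u$ be independent of the new variables.
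\end{proof}

\section{Discussion}\label{S4}
Theorem \ref{Fol} covers every admissible pair of rates, but Theorem \ref{Graph} does not. We have not treated the types $(\gamma,\gamma)$ with $\gamma\geq m$. The case $\gamma=m$ should supply the two orders $3/2$ and $2$ that are missing from Corollary \ref{Orders}. Nor have we treated the type $(\gamma,\mu)$ with $s>1$. Lemma \ref{Limit} still applies there, and a formal computation suggests that $\lambda_-$ stays bounded. The minimizer would then be a graph over one side of a leaf, tending to $-\infty$ at the boundary. In this picture, which we do not prove, case (c) is the threshold at which the solution stops being entire.

We do not know whether superpolynomial growth is possible when $n=4$ or $5$. In $\R^4$ the condition $s<m=1/2$ keeps all of our examples subquadratic, and it would be interesting to decide whether this reflects a general bound.

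Finally, our examples do not settle Question \ref{Q} for the area functional. The fast growth in (b) and (c) comes from a cone whose leaves decay at the slow rate on one side and at the fast rate on the other. We are not aware of an area-minimizing cone with this property.

\end{document}
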